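\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\fG}{{\mathfrak G}}

\begin{document}
\baselineskip=16pt

\title[Toric degenerations of hyperk\"ahler manifolds]{Hyperk\"ahler manifolds have no toric degenerations: arbitrary deformation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\footnotetext{Mathematics Classification Number: 14D06, 14J33, 14J42, 57R20}

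\begin{abstract}
In this paper, we prove that an irreducible holomorphic symplectic manifold of dimension $>2$ is never the general fibre of a projective toric degeneration in the sense of Gross and Siebert. Nothing is assumed about the deformation type. We show that the dual complex of a toric degeneration has zero rational Pontryagin classes, which settles the dimensions divisible by four. In the other dimensions we prove a primitivity theorem for the classes coming from the dual complex, and combine it with recent results on special Lagrangian tori and on the bases of Lagrangian fibrations.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Gross and Siebert \cite{GS0}, \cite{GS1} based their approach to mirror symmetry on \emph{toric degenerations}. The central fibre of such a degeneration is a union of toric varieties, and the family is toroidal outside a set which contains no stratum. The dual intersection complex $B$ is an integral affine manifold with singularities, and plays the part of the base of the Strominger--Yau--Zaslow fibration. In good cases a degeneration can be recovered from $B$ together with some further data \cite{GS2}.

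Toric degenerations exist for abelian varieties, for K3 surfaces, and for Batyrev--Borisov complete intersections \cite{GS0}, \cite{Gr}. It has been hoped that they account for large complex structure limits in general, up to birational modification (see \cite{Gr2} for a survey of the programme). In view of the Beauville--Bogomolov decomposition, one has to ask the following.

\begin{question}\label{question}
Which irreducible holomorphic symplectic manifolds admit a toric degeneration?
\end{question}

Here \emph{irreducible holomorphic symplectic}, or \emph{hyperk\"ahler}, means compact K\"ahler and simply connected, with $H^0(X,\Omega^2_X)$ spanned by a symplectic form.

Maximal degenerations of these manifolds certainly exist. In dimension $2n$ their dual complex is expected to be $\C\p^n$, see \cite{KS}, \cite{Hw}. Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} proved that it has the rational homology of $\C\p^n$. Brown and Mazzon \cite{BM} obtained a homeomorphism for the Hilbert schemes and generalized Kummer varieties of maximally degenerating surfaces. These results do not say whether a toric model can be found.

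Our main theorem answers Question \ref{question} for projective degenerations.

\begin{theorem}\label{main}
Suppose $f:\cX\to C$ is a projective toric degeneration whose general fibre is an irreducible holomorphic symplectic manifold of dimension $2n$. Then $n=1$.
\end{theorem}

Thus no base change or birational modification turns a degeneration of hyperk\"ahler manifolds of dimension $\geq 4$ into a projective toric one.

For even $n$ the proof uses only the foundations in \cite{GS1} and classical topology. For odd $n$ it also uses two results from recent preprints: the existence of special Lagrangian tori near a maximal degeneration (Li \cite{Li1}, \cite{Li2}, Blum--Liu \cite{BL}), and the theorem that the base of a Lagrangian fibration is projective space \cite{OA}. They are stated in \S\ref{inputs} and are used only in \S\ref{sec-torus}.

There are three steps. The first concerns $B$ alone.

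\begin{theorem}\label{pont}
The dual intersection complex of a toric degeneration has zero rational Pontryagin classes. The same holds for every closed tropical manifold as defined in \S\ref{tropical}.
\end{theorem}

Along a cell of $B$, the directions tangent to the cell form a flat subspace with a flat quotient. We patch these local filtrations into a vector bundle whose curvature is strictly upper triangular, and identify this bundle with the tangent microbundle of $B$. The use of nested filtrations with flat graded pieces to kill Chern forms is found in Goresky--Pardon \cite{GP} and in the locally nil-flat connections of Iyer--Simpson \cite[\S 4]{IS}.

If $n$ is even, then $\chi(B)=n+1$ is odd, whereas Theorem \ref{pont} makes the signature zero. If $n$ is odd, the signature theorem gives only a divisibility: an odd prime divides $\int_Bu^n$ for all $u\in H^2(B,\Z)$. The rational cohomology ring cannot contradict this. So we need integral information, and the second step provides it.

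\begin{theorem}\label{inject}
Suppose $\cX\to C$ is a projective toric degeneration with smooth general fibre $X_t$, and $\chi(\cO_{X_t})\neq 0$. Then for every prime $p$ the natural map
$$
H^2(B,\Z/p)\longrightarrow H^2(X_t,\Z/p)
$$
is injective.
\end{theorem}

A nonzero class in the kernel would give a twisted sheaf which is trivial on $X_t$ and acyclic on every stratum of the central fibre. This is parallel to the theorem of Kamenova and Verbitsky \cite{KV} that the pullback of the hyperplane class under a Lagrangian fibration is primitive.

In the third step we show that the class of the vanishing torus in $X_t$ is, up to sign, the $n$-th power of an integral class. For this we turn a special Lagrangian torus into the fibre of a holomorphic Lagrangian fibration by hyperk\"ahler rotation. Engel and Mauri \cite{EM} pass from maximal degenerations to Lagrangian fibrations in their proof of the hyperk\"ahler SYZ conjecture. The last two steps together give $\int_Bu^n=\pm1$, contradicting the first.

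\section{Toric degenerations and their dual complexes}

\subsection{Toric degenerations}

We work over $\C$. Let $C$ be a smooth curve with a point $0$; we shrink $C$ around $0$ when convenient. Let $f:\cX\to C$ be a flat projective morphism of relative dimension $N$ from a normal variety, with irreducible normal fibres $X_t$ for $t\neq0$. Following \cite[\S 4.1]{GS1}, it is a \emph{toric degeneration} if:
\begin{enumerate}
\item $X_0$ is reduced and Gorenstein, its normalization is a disjoint union of toric varieties, and the conductor is the reduced toric boundary. The conductor maps to its image by an unramified, generically two-to-one map, and $X_0$ is the resulting pushout.
\item There is a closed subset $Z\subset\cX$ of relative codimension $\geq2$, containing no toric stratum of $X_0$, with the following property. Near any point of $X_0-Z$, the map $f$ is \'etale locally a monomial on an affine toric variety, vanishing to order one on each toric divisor.
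\end{enumerate}
These conditions are preserved by finite base change on $C$.

\begin{remark}
Theorem \ref{main} also covers projective toric degenerations over $\C[[t]]$. The family and finitely many charts as in (2) are of finite presentation. By Artin approximation we may therefore replace $\C[[t]]$ by a curve, keeping the central fibre and the smoothness and deformation type of the general fibre.
\end{remark}

\subsection{Tropical manifolds}\label{tropical}

Let $B$ be a closed connected $N$-manifold glued from finitely many convex polytopes, the \emph{cells}, by affine identifications of faces. Two faces of one cell may be identified, so $\omega\subset\tau$ always refers to a specified face of the polytope $\tau$. Write $\Lambda_\tau$ for the real tangent space of $\tau$.

We call $B$ a \emph{tropical manifold} if it is provided with the following data.
\begin{enumerate}
\item[(a)] For each cell $\tau$, a vector space $Q_\tau$ of dimension $N-\dim\tau$ and a complete fan $\Sigma_\tau$ in it. The cones correspond to the inclusions $\tau\subset\sigma$. They are identified linearly, and compatibly with faces, with the tangent wedges of $\sigma$ along $\tau$ modulo $\Lambda_\tau$. In particular $\Lambda_\sigma/\Lambda_\tau\subset Q_\tau$.
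\item[(b)] For each $\omega\subset\tau$, an exact sequence
$$
0\to\Lambda_\tau/\Lambda_\omega\to Q_\omega\to Q_\tau\to0
$$
compatible with the identifications in (a), exhibiting $\Sigma_\tau$ as a quotient fan of $\Sigma_\omega$.
\end{enumerate}
By (a) there is a map $S_\tau$ to $Q_\tau$, defined on the cells containing $\tau$, affine on each of them and zero on $\tau$. For a vertex $v$, the map $S_v$ is a PL chart. By (b), if $v$ is a vertex of $\tau$, then $S_\tau$ is $S_v$ followed by $Q_v\to Q_\tau$.

We need these facts from \cite[\S\S 2.2, 4.1]{GS1}. The dual intersection complex $B$ of a toric degeneration is a tropical manifold with lattice polytopes as cells; (b) is the condition that its polyhedral decomposition be toric. The cells $\tau$ correspond to the strata of $X_0$. The normalization $X_\tau$ of a stratum is the toric variety of $\Sigma_\tau$, and we write $O_\tau$ for its open orbit. Along $O_\tau-Z$, the local model of $\cX$ is a smooth factor times the toric variety of the cone over $\tau$. Finally,
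\begin{equation}\label{coh}
H^i(X_0,\cO_{X_0})\cong H^i(B,\C).
\end{equation}

\subsection{The map to the dual complex}

The dual cells of $B$ are cones. So by induction on the strata we can choose a continuous map $\rho:X_0\to B$ which on $X_\tau$ factors through the dual cell of $\tau$, and sends $O_\tau$ to its interior. It is unique up to homotopy. The preimage of a small disc around $0$ retracts onto $X_0$. For small $t\neq0$ we obtain
$$
\pi:X_t\longrightarrow X_0\stackrel{\rho}{\longrightarrow}B.
$$
The map in Theorem \ref{inject} is $\pi^*$.

Let $x$ be a zero-dimensional stratum. In the toric model at $x$, the fibre $X_t$ is a coset of an $N$-dimensional algebraic torus. An orbit $T\subset X_t$ of its maximal compact subgroup, taken near $x$, is called a \emph{vanishing torus}.

\begin{lemma}\label{rho}
{\rm (i)} The map $\rho^*:H^2(B,\Z/p)\to H^2(X_0,\Z/p)$ is injective.

{\rm (ii)} If $B$ is oriented and $X_t$ is smooth, then $\pi^*[{\rm pt}]=\pm[T]$ in $H^N(X_t,\Z)$.
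\end{lemma}
\begin{proof}
(i) The constant sheaf on $X_0$ is resolved by the direct images of the constant sheaves on $\coprod_{\dim\tau=i}X_\tau$, for $i\geq0$. Indeed, the stalk of this complex at a point of $O_\tau$ is the cellular cochain complex of the polytope $\tau$. The resulting spectral sequence has $E_2^{i,0}=H^i(B,\Z/p)$ and edge map $\rho^*$. Complete toric varieties are simply connected, so $E_1^{0,1}=0$. Hence $E_2^{2,0}$ injects into the abutment.

(ii) Take the point of $B$ to be $\rho(x)$, whose only preimage is $x$. In the toric model at $x$, the quotient of $X_0$ by the compact torus is the boundary of a convex cone, hence homeomorphic to $\R^N$. We may take $\rho$ to be this quotient map near $x$, and take the retraction there to be equivariant. Then $\pi$ is locally the projection $\R^N\times T\to\R^N$.
\end{proof}

\subsection{Log canonical centres}

\begin{lemma}\label{lc}
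Suppose $X_t$ is smooth for $t\neq0$. Then $(\cX,X_0)$ is log canonical, and its log canonical centres are the strata of $X_0$. If $X_t$ has trivial canonical bundle, then $\omega_{\cX/C}$ is trivial near $X_0$.
\end{lemma}
\begin{proof}
Since $X_0$ is a Gorenstein Cartier divisor, $K_\cX$ is Cartier. Choose an effective Cartier divisor $H$ containing $Z$ and containing no stratum. Write $\partial X_v$ for the toric boundary of a normalized component $X_v$. The pairs $(X_v,\partial X_v+\epsilon H|_{X_v})$ are log canonical for small $\epsilon>0$. By inversion of adjunction \cite{Ka}, so is $(\cX,X_0+\epsilon H)$ near $X_0$. Therefore $(\cX,X_0)$ is log canonical and none of its centres lies in $H$. Outside $Z$ the pair is toroidal, and there the centres are the strata.

For the last statement, extend a holomorphic volume form to a section of $\omega_{\cX/C}$ which is not identically zero on $X_0$. This line bundle is trivial on each $X_v$. So on each component the section vanishes either everywhere or nowhere. As $X_0$ is connected, it vanishes nowhere.
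\end{proof}

\section{Patching the tangent bundle of a tropical manifold}

In this section $B$ is any closed tropical manifold. No integral structure is used.

\subsection{Local filtrations}

A simplex of the barycentric subdivision is a chain of cells $c=(\tau_0\subset\cdots\subset\tau_k)$. Its vertices are distinct, since the $\tau_i$ have different dimensions. Let $N_\tau$ be the open star of the barycentre of $\tau$, and put
$$
F_\tau:=\Lambda_\tau\oplus Q_\tau .
$$
A chain $c$ defines a filtration $W$ of each $F_{\tau_i}$ by
$$
W_jF_{\tau_i}=
\begin{cases}
\Lambda_{\tau_j} & 0\leq j\leq i,\\
\Lambda_{\tau_i}\oplus(\Lambda_{\tau_j}/\Lambda_{\tau_i}) & i\leq j\leq k,\\
F_{\tau_i} & j=k+1 .
\end{cases}
$$
The graded pieces do not depend on $i$. They are
$$
G_0=\Lambda_{\tau_0},\qquad G_j=\Lambda_{\tau_j}/\Lambda_{\tau_{j-1}}\quad(1\leq j\leq k),\qquad G_{k+1}=Q_{\tau_k}.
$$
Say that a linear map between these spaces, or between steps of their filtrations, is \emph{unipotent for $c$} if it preserves $W$ and induces the identity on the graded pieces.

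\begin{lemma}\label{charts}
{\rm (i)} For each proper face $\omega\subset\tau$ there is an isomorphism $g_{\tau\omega}:F_\omega\to F_\tau$ which is unipotent for every chain containing this inclusion.

{\rm (ii)} There are open embeddings $\varphi_\tau:N_\tau\to F_\tau$ with the following property. Let $x$ lie in the open simplex $c=(\tau_0\subset\cdots\subset\tau_k)$, put $\gamma=\tau_k$, and use $\varphi_\gamma=(w,z)\in\Lambda_\gamma\oplus Q_\gamma$ as coordinates near $x$. Then for $\tau\in c$ we have near $x$
$$
\varphi_\tau(w,z)=A_\tau w+b_\tau(z),
$$
where $A_\tau:\Lambda_\gamma\to W_kF_\tau$ is unipotent for $c$, and $b_\tau$ is continuous with $b_\tau(z)\equiv z$ modulo $W_k$.
\end{lemma}
\begin{proof}
(i) Split the extension $\Lambda_\tau$ of $\Lambda_\tau/\Lambda_\omega$ by $\Lambda_\omega$, and split the sequence in (b). This identifies both $F_\omega$ and $F_\tau$ with $\Lambda_\omega\oplus(\Lambda_\tau/\Lambda_\omega)\oplus Q_\tau$. A splitting of $0\to V'\to V\to V''\to0$ carries any subspace of $V$ containing $V'$ to the sum of $V'$ and its image in $V''$. So the identification is unipotent for every chain through $\omega\subset\tau$.

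(ii) Choose a vertex $v$ of $\tau$ and a splitting $Q_v\cong\Lambda_\tau\oplus Q_\tau$. Let $\varphi_\tau$ be $S_v$ followed by this splitting. Near $x$, each cell containing $\gamma$ is the product of an open set in $\Lambda_\gamma$ and a cone. On all of these cells $S_v$ is affine, and its linear part restricts to the same inclusion $\Lambda_\gamma\subset Q_v$. Modulo $\Lambda_\gamma$ it equals $S_\gamma=z$, by (b). This gives the formula.
\end{proof}

Put $g_{\omega\tau}:=g_{\tau\omega}^{-1}$ and $g_{\tau\tau}:=1$. These maps need not satisfy the cocycle condition, but they do so on the graded pieces.

\subsection{The patched projector}

Let $t_\tau$ be the barycentric coordinates. Choose a smooth function $\eta\geq0$ which vanishes near $0$ and is positive on $[\frac1{N+1},1]$, and put
$$
s_\tau:=\eta(t_\tau)\Big/\Big(\sum_\omega\eta(t_\omega)^2\Big)^{1/2}.
$$
Then $s_\tau$ is smooth on each closed simplex, has compact support in $N_\tau$, and $\sum s_\tau^2=1$. Let $P(x)$ be the endomorphism of $F:=\bigoplus_\tau F_\tau$ with blocks
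$$
P(x)_{\tau\omega}:=s_\tau(x)s_\omega(x)\,g_{\tau\omega}.
$$
When this block is nonzero, $\tau$ and $\omega$ are vertices of the open simplex containing $x$, which specifies the inclusion between them. Thus $P$ is well defined and continuous.

On the closed simplex $c$, only the blocks in $F_c:=\bigoplus_{\tau\in c}F_\tau$ occur. There $P$ preserves the constant filtration $W$. On $Gr^W_jF_c=\R^{k+1}\otimes G_j$ it induces $e_0\otimes1$, where $e_0=s\,s^{\top}$ is the projector onto the unit vector $s=(s_\tau)_{\tau\in c}$. In particular $(P^2-P)^{N+2}=0$.

Let $e(x)$ be the projector onto the generalized $1$-eigenspace of $P(x)$, along the generalized $0$-eigenspace. It is a fixed polynomial in $P(x)$. So it is continuous, it is smooth on closed simplices, it preserves $W$, and it induces $e_0\otimes1$ on the graded pieces. Its image is a real vector bundle $E$ of rank $N$ on $B$.

\begin{proposition}\label{nilflat}
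The rational Pontryagin classes of $E$ vanish.
\end{proposition}
\begin{proof}
Up to a constant, $ch_j(E\otimes\C)$ is represented by the piecewise smooth form $Tr\big(e\,(de)^{2j}\big)$, under the de Rham theorem for simplicial complexes (see \cite{Du}). On the simplex $c$ the trace can be computed on the associated graded, so the form is $N\cdot Tr\big(e_0(de_0)^{2j}\big)$. Since $s^\top s=1$, we have
$$
e_0\,(de_0)^2\,e_0=s\,\Big(\sum_\tau ds_\tau\wedge ds_\tau\Big)\,s^\top=0 .
$$
As $(de_0)^2$ commutes with $e_0$, the form is zero for $j\geq1$.
\end{proof}

\subsection{Comparison with the tangent microbundle}

\begin{proposition}\label{micro}
The topological tangent microbundle of $B$ is isomorphic to the microbundle underlying $E$.
\end{proposition}
\begin{proof}
For $(x,y)$ close to the diagonal of $B\times B$, put
$$
\lambda(x,y):=e(x)\Big(\big(s_\tau(x)\,(\varphi_\tau(y)-\varphi_\tau(x))\big)_\tau\Big)\in E_x .
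$$
This is defined and continuous because $s_\tau$ has compact support in $N_\tau$. It vanishes on the diagonal.

Fix $x_0$ in the open simplex $c$, and let $x$ and $y=(w,z)$ vary in a small neighbourhood of $x_0$. Only the $s_\tau$ with $\tau\in c$ are nonzero on this neighbourhood. So the description of $e(x)$ in terms of the filtration of $F_c$ holds throughout it. By Lemma \ref{charts},
$$
\lambda(x,y)=A(x)\,w+b(x,z),
$$
where $A(x):\Lambda_\gamma\to W_kF_c$ is a filtered linear map inducing $w\mapsto s(x)\otimes w$ on the graded pieces. In particular $A(x)$ is injective. Furthermore
$$
\lambda(x,y)\equiv s(x)\otimes\big(z-z(x)\big)\pmod{W_k}.
$$
For given $x$, the value $\lambda(x,y)$ therefore determines first $z$ and then $w$.

By compactness, $(x,y)\mapsto(x,\lambda(x,y))$ is injective on a neighbourhood of the diagonal. By invariance of domain it is a homeomorphism onto a neighbourhood of the zero section of $E$.
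\end{proof}

\begin{proof}[Proof of Theorem \ref{pont}]
The rational Pontryagin classes of a manifold depend only on its topological tangent microbundle, and they agree with the usual ones for a microbundle underlying a vector bundle \cite{KSi}. Now apply Propositions \ref{nilflat} and \ref{micro}.
\end{proof}

\subsection{Consequences of the signature theorem}

\begin{corollary}\label{sign}
Suppose $B$ is a closed oriented tropical manifold.

{\rm (i)} Its Euler characteristic is even.

{\rm (ii)} If $\dim B=2n$ and $p$ is an odd prime dividing $n$, then $p$ divides $\int_Bu^n$ for every $u\in H^2(B,\Z)$.
\end{corollary}
\begin{proof}
By Theorem \ref{pont}, the Hirzebruch class is $L(B)=1$.

(i) By Poincar\'e duality, $\chi(B)$ is even unless $4$ divides $\dim B$. In that case it is congruent modulo $2$ to the signature, which is zero.

(ii) Put $k=n-p+1$. Represent $u$ by a PL map to a complex projective space, transverse to a linear subspace of codimension $k$. The preimage of this subspace is a PL manifold $V$ of dimension $2(p-1)$, and
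$$
{\rm sign}(V)=\int_B(\tanh u)^k\,L(B)=a\int_Bu^n,
$$
where $a$ is the coefficient of $u^{p-1}$ in $(\tanh u/u)^k$. In degrees $\leq p-1$ the coefficients of $1/\cosh u$ and of $\sinh u/u$ are $p$-integral, except for the coefficient $1/p!$ of $u^{p-1}$ in the latter. Hence $a-k/p!$ is $p$-integral. Since $k\equiv1\pmod p$, the denominator of $a$ is divisible by $p$.
\end{proof}

\begin{corollary}\label{even}
Suppose the general fibre of a toric degeneration has $H^N(X_t,\cO)\neq0$. Then $B$ is orientable and $\chi(\cO_{X_t})$ is even.
\end{corollary}
\begin{proof}
By semicontinuity and \eqref{coh}, $H^N(B,\C)\neq0$. By flatness and \eqref{coh}, $\chi(\cO_{X_t})=\chi(B)$. Apply Corollary \ref{sign}(i).
\end{proof}

Note that $X_t$ is allowed to be singular here.

\section{Primitivity of the classes from the dual complex}

We now prove Theorem \ref{inject}. Identify $\Z/p$ with $\mu_p$, and suppose $a\in H^2(B,\mu_p)$ satisfies $\pi^*a=0$.

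By proper base change, after an \'etale base change on $C$ the class $\rho^*a$ is the restriction of the class of a $\mu_p$-gerbe $\fG\to\cX$. This gerbe is trivial on the geometric generic fibre. So after a finite base change we may fix a section of $\fG$ over $\cX^*:=\cX-X_0$. The pullback of $\fG$ to each $X_\tau$ is also trivial, because $\rho$ is null-homotopic there. We fix trivializations on the $X_\tau$; they are unique up to isomorphism since $H^1(X_\tau,\mu_p)=0$.

We will show that the section extends over $\cX$.

\subsection{An Euler characteristic for twisted sheaves}

A \emph{twisted sheaf} is a coherent sheaf on $\fG$ of weight one. A trivialization of $\fG$ over a scheme gives a twisted line bundle $M$ with $M^{\otimes p}\cong\cO$. Tensoring with $M^{-1}$ turns twisted sheaves on that scheme into ordinary ones, and we call this \emph{untwisting}. The next lemma is an elementary form of the geometric Euler characteristic of Lieblich \cite{Lie}.

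\begin{lemma}\label{fake}
There is a function $\chi'$ with values in $\Q$, defined on twisted sheaves with proper support, which is additive in exact sequences and constant in flat families over $C$. If $\cG$ is the direct image of a twisted sheaf under a finite map from a proper scheme on which $\fG$ is trivialized, then $\chi'(\cG)$ is the Euler characteristic of the untwisted sheaf.
\end{lemma}
\begin{proof}
Since $\cX$ is quasi-projective, Gabber's theorem \cite{dJ} gives a twisted vector bundle $V$ of rank $r>0$. The bundle $(V^\vee)^{\otimes p}$ descends to $\cX$. The classes of rank zero in $K^0(\cX)\otimes\Q$ are nilpotent. So there is a unique class $\kappa$ of rank $1/r$ with $\kappa^p\cdot[(V^\vee)^{\otimes p}]=1$. Put
$$
\chi'(\cG):=\chi\big((\cG\otimes V^\vee)\cdot\kappa\big).
$$
This is additive and constant in flat families. On a scheme where $\fG$ is trivialized we can write $V=V'\otimes M$. By uniqueness, $\kappa$ restricts there to $[V'^\vee]^{-1}$. The projection formula gives the last statement.
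\end{proof}

\subsection{The local coverings}

Trivialize $\fG$ over an \'etale open subset of $\cX$. The chosen section then becomes a $\mu_p$-torsor away from $X_0$. Let $\theta:Y\to\cX$ be the normalization of our open subset in this torsor. Changing the trivialization twists $Y$ by an \'etale $\mu_p$-torsor. Consequently the weight one eigensheaves of $\theta_*\cO_Y$ glue to a twisted sheaf $\cF$ on $\cX$, and the same holds for other sheaves canonically attached to $Y$. The sheaf $\cF$ is flat over $C$, and on $X_t$ it untwists to $\cO_{X_t}$. Thus
\begin{equation}\label{chiF}
\chi'(\cF|_{X_0})=\chi(\cO_{X_t}).
\end{equation}

Make one more base change, ramified to order $p$ at $0$. By Abhyankar's lemma we may then assume that $\theta$ is \'etale at the generic points of $X_0$. So $\theta$ is \'etale in codimension one, and the central fibre $Y_0$ is reduced.

For a cell $\tau$, let $Y_\tau$ be the normalization of $(Y\times_\cX X_\tau)_{\rm red}$. Using the trivialization of $\fG$ on $X_\tau$, it is globally defined. It has an action of $\mu_p$ with quotient $X_\tau$.

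\begin{lemma}\label{types}
For each $\tau$, one of the following holds:
\begin{enumerate}
\item[(I)] $\mu_p$ acts trivially on $Y_\tau$;
\item[(II)] $Y_\tau$ is the normalization of $X_\tau$ in an isogeny of degree $p$ onto $O_\tau$;
\item[(III)] $Y_\tau$ consists of $p$ copies of $X_\tau$.
\end{enumerate}
If one cell is of type {\rm (III)}, then all are.
\end{lemma}
\begin{proof}
Let $v$ be a vertex. The map $f$ is smooth along $O_v-Z$, so $\theta$ is \'etale there by purity. Since $Z$ has codimension $\geq2$ in $O_v$, purity on $O_v$ shows that $Y_v$ is \'etale over all of $O_v$. Hence $Y_v$ is the covering defined by a character $\xi_v$ of the lattice $\pi_1(O_v)\subset Q_v$.

Let $\tau$ contain $v$, and consider a point of $O_\tau-Z$. The local fundamental group of $\cX^*$ at this point is the lattice spanned by the cone over $\tau$, and $Y$ is given locally by a character of this lattice. The character kills the generator of the ray through $v$, because $\theta$ is generically \'etale along $X_v$. The quotient by that generator is the local fundamental group of $O_v$, namely the lattice of $\Lambda_\tau$. On it the character is the restriction of $\xi_v$.

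If this restriction is nontrivial, then $\theta$ is totally ramified along $O_\tau-Z$ and we are in case (I). Otherwise $\theta$ is \'etale along $O_\tau-Z$, and $Y_\tau$ agrees there with the restriction of $Y_v$. So $Y_\tau$ is the covering defined by the character which $\xi_v$ induces on $\pi_1(O_\tau)$. This is case (II) if $\xi_v\neq1$, and case (III) if $\xi_v=1$.

Thus $\tau$ is of type (III) exactly when $\xi_v=1$, for any vertex $v$ of $\tau$. The last statement follows because $B$ is connected.
\end{proof}

The definition of a toric degeneration gives no local model along $Z$. We control $Y$ there by the theory of log canonical centres. Let $Y^k$ be the reduced preimage in $Y$ of the union of the strata of dimension $\leq k$. Let $\cI_\tau\subset\cO_{Y_\tau}$ be the ideal of the reduced preimage of the toric boundary of $X_\tau$.

\begin{lemma}\label{filtration}
The variety $Y^k-Y^{k-1}$ is normal. The ideal of $Y^{k-1}$ in $Y^k$ is the direct image of $\bigoplus_{\dim X_\tau=k}\cI_\tau$.
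\end{lemma}
\begin{proof}
The map $\theta$ is finite, Galois and crepant. By Lemma \ref{lc} and \cite[\S 2.3]{Ko}, the pair $(Y,Y_0)$ is log canonical, and its centres are the irreducible components of the preimages of strata.

For a log canonical pair, any union of centres is seminormal, the intersection of two centres is a union of centres, and minimal centres are normal \cite{Am}, \cite{Fu}. So $Y^k$ is seminormal. On $Y-Y^{k-1}$ the centres of dimension $k$ are minimal, hence normal and pairwise disjoint. This proves the first statement.

The normalization of $Y^k$ is $\coprod_{\dim X_\tau=k}Y_\tau$, and it is an isomorphism outside $Y^{k-1}$. A local function on the normalization which vanishes over $Y^{k-1}$ is therefore constant on the fibres. By seminormality it descends to $Y^k$.
\end{proof}

\subsection{The injectivity}

\begin{proof}[Proof of Theorem \ref{inject}]
Since $Y_0=Y^N$, Lemma \ref{filtration} gives a filtration of $\cF|_{X_0}$. Its graded pieces are sums of the direct images of the weight one eigensheaves $\cI_\tau^{(1)}$. By \eqref{chiF} and Lemma \ref{fake},
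$$
\chi(\cO_{X_t})=\sum_\tau\chi\big(X_\tau,\cI_\tau^{(1)}\big).
$$
In case (I), $\cI_\tau^{(1)}=0$. In case (II), $Y_\tau$ is a complete toric variety and $\cI_\tau$ is its canonical sheaf, so the total cohomology of $\cI_\tau$ has dimension one. The invariant part of this cohomology is the cohomology of the canonical sheaf of $X_\tau$, which already has dimension one. Hence $\cI_\tau^{(1)}$ is acyclic.

As $\chi(\cO_{X_t})\neq0$, some cell is of type (III). By Lemma \ref{types}, all cells are. By the normality in Lemma \ref{filtration}, every point of $X_0$ then has $p$ distinct preimages in $Y$. So $\mu_p$ acts freely on $Y$, and $Y$ is a torsor over the whole of its base. This means that the section of $\fG$ extends over $\cX$. Therefore $\rho^*a=0$, and $a=0$ by Lemma \ref{rho}(i).
\end{proof}

\section{The class of the vanishing torus}\label{sec-torus}

\subsection{Special Lagrangian tori and Lagrangian fibrations}\label{inputs}

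Consider a polarized algebraic family of $N$-dimensional Calabi--Yau manifolds over a punctured curve, with a semistable model. Recall that the essential skeleton is the subcomplex of the dual complex spanned by the components along which a relative volume form vanishes to the lowest order. An $N$-dimensional face of it corresponds to a point where the family is given by $z_0\cdots z_N=t$. Near this point, $X_t$ contains the tori on which all the $|z_i|$ are constant.

\begin{theorem}[Li, Blum--Liu]\label{syz}
Suppose the essential skeleton has dimension $N$. Then for small $t\neq0$ the fibre $X_t$ contains a torus which is special Lagrangian for the Ricci-flat metric in the class of the polarization. It can be taken isotopic to a torus $\{|z_i|={\rm const}\}$ attached to an $N$-dimensional face of the essential skeleton.
\end{theorem}

This is a small part of the metric SYZ conjecture. In \cite{Li1}, special Lagrangian fibrations are constructed by perturbing the above tori, under a hypothesis on the non-archimedean Monge--Amp\`ere equation. The unconditional statement comes from combining \cite{Li2} with \cite{BL}. See also \cite{EM} for the hyperk\"ahler case.

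\begin{theorem}\label{base}
Suppose $X$ is a projective irreducible holomorphic symplectic manifold of dimension $2n$, and $L\subset X$ is a holomorphic Lagrangian subtorus. Then there is a Lagrangian fibration $X\to\p^n$ whose general fibre is a deformation of $L$.
\end{theorem}

The existence of a fibration onto a normal projective base answers a question of Beauville. It is due to Greb--Lehn--Rollenske \cite{GLR}, Hwang--Weiss \cite{HW} and Matsushita \cite{Ma}. The base was shown to be $\p^n$ by Hwang \cite{Hw} when it is smooth, and in general in \cite{OA}.

\subsection{Hyperk\"ahler rotation}

Let $X$ be an irreducible holomorphic symplectic manifold of dimension $2n$, with Beauville--Bogomolov form $q$. We use the Fujiki relation $\int_X\alpha^{2n}=c\,q(\alpha)^n$, where $c>0$ (see \cite{Hu}). If $U\in H^2(X,\R)$ satisfies $U^{n+1}=0$, then $q(U)=0$. Expanding the relation for $\alpha+sU$ gives
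\begin{equation}\label{fujiki}
\int_XU^n\alpha^n=c'\,q(U,\alpha)^n\qquad\text{for all }\alpha\in H^2(X,\C),
\end{equation}
with $c'>0$ independent of $U$. In particular $U^n\neq0$ if $U\neq0$.

\begin{proposition}\label{power}
Suppose $n\geq2$, and $L\subset X$ is a special Lagrangian torus for a Ricci-flat K\"ahler metric. Suppose that $U^n=d\,[L]$ for an integer $d$ and a nonzero class $U\in H^2(X,\Z)$ with $U^{n+1}=0$. Then $[L]=\pm h^n$ for some $h\in H^2(X,\Z)$ with $h^{n+1}=0$.
\end{proposition}
\begin{proof}
By \eqref{fujiki}, $d\neq0$ and
\begin{equation}\label{period}
\int_L\alpha^n=\frac{c'}{d}\,q(U,\alpha)^n .
\end{equation}
Let $\omega_I,\omega_J,\omega_K$ be the K\"ahler forms of the hyperk\"ahler metric, where $I$ is the given complex structure. The holomorphic symplectic form is $\sigma=\omega_J+i\omega_K$. Since $L$ is Lagrangian for $\omega_I$, \eqref{period} gives $q(U,\omega_I)=0$. After multiplying $\sigma$ by a phase we also have $q(U,\omega_K)=0$.

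The special Lagrangian $L$ is calibrated by the real part of a phase times $\sigma^n/n!$. So by \eqref{period},
$$
{\rm vol}(L)=\frac1{n!}\Big|\int_L\sigma^n\Big|=\frac1{n!}\Big|\int_L\omega_J^n\Big| .
$$
This is the case of equality in Wirtinger's inequality, so $L$ is a complex submanifold for $J$. As $\omega_I$ vanishes on $L$, so does $\omega_K$. Thus $L$ is holomorphic Lagrangian in $(X,J)$. Being compact K\"ahler and diffeomorphic to a torus, it is a complex torus \cite{Ca}. Note also that $q(U,\omega_J)\neq0$.

Every real class $\alpha$ orthogonal to $U$ restricts to zero on $L$. Indeed, $\alpha|_L$ is of type $(1,1)$ because $L$ is holomorphic Lagrangian. By \eqref{period}, $\int_L(\omega_J+s\alpha)^n$ does not depend on $s$. So $\alpha|_L$ is primitive and $\int_L\alpha^2\omega_J^{n-2}=0$, and the Hodge index theorem gives $\alpha|_L=0$. By Voisin's theorem \cite{Vo}, $L$ therefore deforms as a Lagrangian submanifold along with every small deformation of $(X,J)$ whose period is orthogonal to $U$.

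The period of $(X,J)$ is orthogonal to the nondegenerate plane spanned by $U$ and $\omega_J$. Choose a rational class $\beta$ close to $[\omega_J]$. There is a nearby period orthogonal to $U$ and $\beta$. The corresponding deformation $X'$ is projective, since $q(\beta)>0$ \cite{Hu}. It contains a Lagrangian torus of class $\pm[L]$. Apply Theorem \ref{base} to $X'$, and let $h$ be the pullback of the hyperplane class.
\end{proof}

\begin{corollary}\label{torus}
Suppose $\cX\to C$ is a projective toric degeneration whose general fibre is irreducible holomorphic symplectic of dimension $2n\geq4$. Suppose $u\in H^2(B,\Z)$ has $\pi^*u\neq0$. Then for small $t$ the vanishing torus has class $[T]=\pm h^n$, for some $h\in H^2(X_t,\Z)$ with $h^{n+1}=0$.
\end{corollary}
\begin{proof}
We first choose a semistable model. Take a projective toroidal resolution of $\cX-Z$. Extend it to a log resolution of $(\cX,X_0)$ without further change over $\cX-Z$. Then apply the base change and toroidal subdivision of \cite{KKMS}. The resulting semistable model is toroidal over the complement of $Z$ in the base change of $\cX$.

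By Lemma \ref{lc}, the essential skeleton is spanned by the components of log discrepancy zero for $(\cX,X_0)$. Its faces correspond to strata whose images are log canonical centres, and so are not contained in $Z$. Hence the skeleton has dimension $2n$, and its $2n$-dimensional faces are those lying over the zero-dimensional strata of $X_0$. The tori attached to them are vanishing tori, since the modification is toric there.

By Theorem \ref{syz} and Lemma \ref{rho}(ii), $X_t$ contains a special Lagrangian torus $L$ with $[L]=\pm[T]=\pm\pi^*[{\rm pt}]$. Here $B$ is orientable by Corollary \ref{even}. Put $U=\pi^*u$. Then $U^n$ is an integer multiple of $[L]$, and $U^{n+1}=0$ because $\dim B=2n$. Proposition \ref{power} applies.
\end{proof}

\section{The nonexistence of toric degenerations}

\begin{proof}[Proof of Theorem \ref{main}]
We have $h^{2j}(\cO_{X_t})=1$ for $0\leq j\leq n$, and the odd cohomology of $\cO_{X_t}$ vanishes. So $\chi(\cO_{X_t})=n+1$. By Corollary \ref{even}, $B$ is orientable and $n$ is odd. Suppose that $n\geq3$.

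By semicontinuity and \eqref{coh}, $H^2(B,\Q)\neq0$. Choose $u\in H^2(B,\Z)$ whose image modulo torsion is primitive. Put
$$
U:=\pi^*u,\qquad d:=\int_Bu^n .
$$
The class $u$ is nonzero modulo every prime. By Theorem \ref{inject}, so is $U$. In other words $U$ is a primitive element of the free abelian group $H^2(X_t,\Z)$.

By Lemma \ref{rho}(ii) and Corollary \ref{torus},
$$
U^n=\pm d\,[T]=\pm d\,h^n
$$
for an integral class $h$ with $h^{n+1}=0$. Apply \eqref{fujiki} to both sides. We obtain $q(U,\alpha)^n=\pm d\,q(h,\alpha)^n$ for all $\alpha$. Since $q$ is nondegenerate, $U=m\,h$ for a rational number $m$ with $m^n=\pm d$. As $d$ is an integer, so is $m$. As $U$ is primitive, $m=\pm1$. Therefore $d=\pm1$.

On the other hand, $n$ has an odd prime factor $p$, and $p$ divides $d$ by Corollary \ref{sign}(ii). This is a contradiction.
\end{proof}

\begin{corollary}
Let $\cX^*\to C-\{0\}$ be a projective family of irreducible holomorphic symplectic manifolds of dimension $\geq4$. No finite base change of it is birational over the base to a projective toric degeneration with smooth general fibre of trivial canonical class.
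\end{corollary}
\begin{proof}
The general fibre of such a model would be birational to a fibre of $\cX^*$. The fundamental group and the space of holomorphic two-forms are birational invariants. The top power of the two-form is a nonzero section of the trivial canonical bundle, so the form is symplectic. The general fibre would thus be irreducible holomorphic symplectic, and Theorem \ref{main} applies.
\end{proof}

The obstruction comes from condition (b) of \S\ref{tropical}, which makes the local monodromy groups of the affine structure unipotent. By Corollary \ref{sign}, no manifold homotopy equivalent to $\C\p^n$ with $n\geq2$ satisfies it. A version of the Gross--Siebert construction for hyperk\"ahler manifolds will need other local models, whose monodromy carries the Pontryagin classes of the base. It would be interesting to find a small list of models which suffices.

Our argument for odd $n$ uses the smoothness of the general fibre, and we do not know whether the theorem extends to singular symplectic varieties in those dimensions. It also leaves open whether maximal degenerations of hyperk\"ahler manifolds can have semistable models with trivial canonical bundle, since the components of such a model need not be toric.

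\begin{thebibliography}{KKMS}

\bibitem[Am]{Am} F. Ambro, {\em Basic properties of log canonical centers}, Classification of algebraic varieties, Eur. Math. Soc., 2011, 39--48.

\bibitem[BL]{BL} H. Blum, Y. Liu, {\em Valuative independence for Calabi--Yau varieties}, preprint, 2026.

\bibitem[BM]{BM} M. Brown, E. Mazzon, {\em The essential skeleton of a product of degenerations}, Compos. Math. \textbf{155} (2019), 1259--1300.

\bibitem[Ca]{Ca} F. Catanese, {\em Deformation in the large of some complex manifolds, I}, Ann. Mat. Pura Appl. \textbf{183} (2004), 261--289.

\bibitem[dJ]{dJ} A. J. de Jong, {\em A result of Gabber}, preprint; see also J.-L. Colliot-Th\'el\`ene, A. Skorobogatov, {\em The Brauer--Grothendieck group}, Springer, 2021, Chapter 4.

\bibitem[Du]{Du} J. Dupont, {\em Curvature and characteristic classes}, Lecture Notes in Math. \textbf{640}, Springer, 1978.

\bibitem[EM]{EM} P. Engel, M. Mauri, {\em Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

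\bibitem[Fu]{Fu} O. Fujino, {\em Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 727--789.

\bibitem[GP]{GP} M. Goresky, W. Pardon, {\em Chern classes of automorphic vector bundles}, Invent. Math. \textbf{147} (2002), 561--612.

\bibitem[GLR]{GLR} D. Greb, C. Lehn, S. Rollenske, {\em Lagrangian fibrations on hyperk\"ahler manifolds: on a question of Beauville}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013), 375--403.

\bibitem[Gr]{Gr} M. Gross, {\em Toric degenerations and Batyrev--Borisov duality}, Math. Ann. \textbf{333} (2005), 645--688.

\bibitem[Gr2]{Gr2} M. Gross, {\em Mirror symmetry and the Strominger--Yau--Zaslow conjecture}, Current developments in mathematics 2012, Int. Press, 2013, 133--191.

\bibitem[GS0]{GS0} M. Gross, B. Siebert, {\em Affine manifolds, log structures, and mirror symmetry}, Turkish J. Math. \textbf{27} (2003), 33--60.

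\bibitem[GS1]{GS1} M. Gross, B. Siebert, {\em Mirror symmetry via logarithmic degeneration data I}, J. Differential Geom. \textbf{72} (2006), 169--338.

\bibitem[GS2]{GS2} M. Gross, B. Siebert, {\em From real affine geometry to complex geometry}, Ann. of Math. \textbf{174} (2011), 1301--1428.

\bibitem[Hu]{Hu} D. Huybrechts, {\em Compact hyperk\"ahler manifolds: basic results}, Invent. Math. \textbf{135} (1999), 63--113; erratum, \textbf{152} (2003), 209--212.

\bibitem[Hw]{Hw} J.-M. Hwang, {\em Base manifolds for fibrations of projective irreducible symplectic manifolds}, Invent. Math. \textbf{174} (2008), 625--644.

\bibitem[HW]{HW} J.-M. Hwang, R. Weiss, {\em Webs of Lagrangian tori in projective symplectic manifolds}, Invent. Math. \textbf{192} (2013), 83--109.

\bibitem[IS]{IS} J. N. Iyer, C. Simpson, {\em Regulators of canonical extensions are torsion: the smooth divisor case}, arXiv preprint, 2007.

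\bibitem[KV]{KV} L. Kamenova, M. Verbitsky, {\em Pullbacks of hyperplane sections for Lagrangian fibrations are primitive}, Commun. Contemp. Math. \textbf{21} (2019).

\bibitem[Ka]{Ka} M. Kawakita, {\em Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007), 129--133.

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, {\em Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer, 1973.

\bibitem[KSi]{KSi} R. Kirby, L. Siebenmann, {\em Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies \textbf{88}, Princeton, 1977.

\bibitem[Ko]{Ko} J. Koll\'ar, {\em Singularities of the minimal model program}, Cambridge Tracts in Math. \textbf{200}, 2013.

\bibitem[KLSV]{KLSV} J. Koll\'ar, R. Laza, G. Sacc\`a, C. Voisin, {\em Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier \textbf{68} (2018), 2837--2882.

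\bibitem[KS]{KS} M. Kontsevich, Y. Soibelman, {\em Homological mirror symmetry and torus fibrations}, Symplectic geometry and mirror symmetry (Seoul, 2000), World Scientific, 2001, 203--263.

\bibitem[Li1]{Li1} Y. Li, {\em Metric SYZ conjecture and non-Archimedean geometry}, Duke Math. J. \textbf{172} (2023), 3227--3255.

\bibitem[Li2]{Li2} Y. Li, {\em Valuative independence and metric SYZ conjecture}, preprint, 2026.

\bibitem[Lie]{Lie} M. Lieblich, {\em Moduli of twisted sheaves}, Duke Math. J. \textbf{138} (2007), 23--118.

\bibitem[Ma]{Ma} D. Matsushita, {\em On almost holomorphic Lagrangian fibrations}, Math. Ann. \textbf{358} (2014), 565--572.

\bibitem[OA]{OA} OpenAI, {\em Projective-space bases of Lagrangian fibrations}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Vo]{Vo} C. Voisin, {\em Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des vari\'et\'es symplectiques holomorphes}, Complex projective geometry, London Math. Soc. Lecture Note Ser. \textbf{179}, 1992, 294--303.

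\end{thebibliography}
\end{document}
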